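\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newcommand\bE{{\mathbb E}}
\newcommand\bP{{\mathbb P}}
\newcommand\cL{{\mathcal L}}
\newcommand\cX{{\mathcal X}}
\newcommand\cE{{\mathcal E}}
\newcommand\cD{{\mathcal D}}
\newcommand\cK{{\mathcal K}}
\newcommand\cJ{{\mathcal J}}
\newcommand\ve{\varepsilon}
\newcommand\La{\Lambda}
\newcommand\dep{\mathsf d}
\newcommand\be{\mathbf e}

\begin{document}

\title[Cutoff for boundary driven exclusion]{Cutoff for boundary driven non-gradient exclusion processes with weak speed change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an exclusion process with speed change in a cylinder of side $N$, in any dimension, whose two ends are kept at different densities. The exchange rates are reversible for the Bernoulli measures and differ from one by a small amount independent of $N$. They need be neither gradient nor attractive. We prove that the total variation distance from the non-equilibrium stationary state has cutoff, at a time of order $N^2\log N$ and in a window of order $N^2$. The main step is a Lipschitz estimate for the semigroup, uniform in $N$ and in the configuration, which we deduce from a local bound on the entropy production.
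\end{abstract}

\maketitle

\section{Introduction}

A lattice gas placed between two reservoirs of different densities relaxes to a stationary state that carries a current. This state is not reversible, it has long range correlations \cite{spohn}, and in general there is no formula for it. The hydrodynamic limit describes the relaxation of the density profile, which takes a time of order $N^2$ in a system of linear size $N$. The law of the whole configuration is expected to relax later, at a time of order $N^2\log N$, and to do so abruptly. This abrupt convergence is called \emph{cutoff}.

The existing results concern the symmetric \emph{simple} exclusion. Without reservoirs, cutoff is proved in \cite{lacoin} on the segment and in \cite{HKS} on a large class of graphs. For reservoirs with equal densities, when the process is reversible, see \cite{GJMM} and \cite{salez}. For different densities, cutoff on the segment was conjectured in \cite{GNS} and proved by Tran \cite{tran}, whose theorem is the closest to ours. Other graphs are considered in the preprint \cite{CJM}, and in \cite{SS} the mixing time on an arbitrary graph is determined up to logarithmic factors.

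These works rely on special features of the simple exclusion: closed equations for the correlations, monotonicity, negative dependence, or an explicit stationary measure. All of them can be destroyed by an arbitrarily small dependence of the jump rates on the neighbouring sites. For such processes \emph{with speed change} one knows the hydrodynamic limit \cite{FUY}, with a rate \cite{FGW}, and the decay of correlations in equilibrium \cite{GY}. We know of no published cutoff result for them in contact with different reservoirs.

In this paper we prove cutoff when the speed change is weak. The system lives in a $d$-dimensional cylinder of side $N$. The contents of a bond $e$ are exchanged at a rate $c_e(\eta)$ that depends on the sites around $e$, with $|c_e-1|\le\delta$. The two reservoirs have arbitrary densities in $(0,1)$. We show that, if $\delta$ is below a threshold independent of $N$, the distance from stationarity falls from one to zero in a window of order $N^2$ around a time
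\begin{equation*}
t_N=\big(1+o_\delta(1)\big)\,\frac{d}{2\pi^2}\,N^2\log N ,
\end{equation*}
where $o_\delta(1)$ vanishes as $N\to\infty$ and then $\delta\to0$. The precise statement is in Section \ref{sec:thm}.

Although $\delta$ is small, the perturbation acts on $N^d$ bonds during a time larger than $N^2$, so the path measure cannot be compared with that of the simple exclusion. Moreover, under the natural coupling of two copies, one discrepancy creates others at a rate of order $\delta$. We prove that nevertheless the semigroup increases the Lipschitz constant of a function by at most a factor $4$, at all times. The smallness of $\delta$ is essential in our argument, and we do not treat general rates or interacting Gibbs measures.

The proof is organized as follows. We start from the estimate of the Dirichlet form with respect to a Bernoulli measure with slowly varying density, as in \cite{ELS} and \cite[Section 5]{DMO}, which is uniform in the initial configuration. We localize it in the spirit of \cite{HS} and \cite{fritz}, but with conditional entropies in place of marginal ones. We then follow one discrepancy as a passive mark. The terms that create new discrepancies are odd under an exchange, so after a summation by parts they are controlled by the entropy production and a Caccioppoli inequality. Different inequalities of this name are used in equilibrium in \cite{GGM} and \cite{FGW}. An argument over all scales, modelled on the perturbative proof of H\"older regularity for parabolic systems, gives the Lipschitz estimate. At the lattice scale we adapt the entropy argument of \cite{BDKY}. Finally we pass from the Wasserstein distance to total variation. This route to cutoff is taken in \cite{BBL}, \cite{PS} and \cite{ped} under contraction or curvature assumptions, which here are replaced by a direct smoothing estimate. The lower bound on $t_N$ follows the first Fourier mode, as in \cite{wilson}.

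\section{Speed change exclusion with reservoirs}

Fix integers $d,R\ge1$ and $\rho_*\in(0,1/2]$. For $N\ge R+2$ let
$$\La=\{1,\dots,N\}\times(\mathbb Z/N\mathbb Z)^{d-1},\qquad \Omega=\{0,1\}^\La .$$
We denote by $|x-y|$ the sup distance in $\La$ and by $B(z,n)$ the closed ball. The \emph{depth} of a site is $\dep(x)=\min\{x_1,N+1-x_1\}$, and $\partial\La=\{x:\dep(x)=1\}$. The configuration $\eta^x$ is obtained by flipping $\eta(x)$, and $\eta^{x,y}$ by exchanging $\eta(x)$ and $\eta(y)$. For a nearest neighbour bond $e=\{x,y\}$ we write $\eta^e=\eta^{x,y}$ and $\nabla_ef(\eta)=f(\eta^e)-f(\eta)$.

Let $\rho_\pm\in[\rho_*,1-\rho_*]$, and let $\varrho(x)$ be the affine function of $x_1$ equal to $\rho_-$ at $x_1=1$ and to $\rho_+$ at $x_1=N$. The generator is
\begin{equation}\label{gen}
Lf=\sum_e c_e\nabla_ef+\sum_{x\in\partial\La}(\Pi_xf-f),
\end{equation}
where $\Pi_x$ averages $\eta(x)$ with the Bernoulli law of parameter $\varrho(x)$. We assume that
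\begin{equation}\label{hyp}
c_e(\eta)\ \text{depends only on }\{\eta(x):1\le \mathrm{dist}(x,e)\le R\},\qquad |c_e-1|\le\delta\le\tfrac12 .
\end{equation}
In particular $c_e(\eta^e)=c_e(\eta)$. An example is
$$c_{\{x,x+\be_i\}}(\eta)=1+\delta\,\eta(x-\be_i)\,\eta(x+2\be_i),$$
with $\eta=0$ outside $\La$. For $\delta>0$ it is neither gradient nor attractive.

The process $\eta_t$ is irreducible. We call $\bar\mu$ its stationary measure, $P_t$ its semigroup and $\mu_t$ its law at time $t$, and we write $f_t=P_tf$. The constants $C,c>0$ depend only on $d,R,\rho_*$, and any further dependence is shown by a subscript. We will often sum by parts:
\begin{equation}\label{parts}
\sum_\eta h\,g=-\frac12\sum_\eta g\,\nabla_eh\qquad\text{if } g(\eta^e)=-g(\eta)\text{ for all }\eta .
\end{equation}
Finally, $\Delta$ is the generator of the random walk on $\La$ that crosses each bond at rate one and is killed at rate one on $\partial\La$.

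\section{The distances}

The Lipschitz constant of $f:\Omega\to\mathbb R$ for the Hamming distance, and the corresponding Wasserstein distance, are
$$\|f\|=\max_{\eta,x}|f(\eta^x)-f(\eta)|,\qquad W(\mu,\mu')=\sup_{\|f\|\le1}|\mu(f)-\mu'(f)| .$$
Recall that $W$ is also the minimal expected Hamming distance over all couplings.

A \emph{move} is either an exchange $\eta\to\eta^{x,y}$, of size $|x-y|$, or a flip $\eta\to\eta^x$, of size $\dep(x)$. The H\"older constant $[f]$ is the smallest number such that every move of size $r$ changes $f$ by at most $[f]\sqrt r$. Thus $\|f\|\le\sqrt N\,[f]$.

We set
$$D_N(t)=\max_\eta\|P_t(\eta,\cdot)-\bar\mu\|_{TV},\qquad w_N(t)=\max_\eta W\big(P_t(\eta,\cdot),\bar\mu\big),$$
and
\begin{equation}\label{tN}
t_N=\inf\{t:\ w_N(t)\le N^{d/2}\}.
\end{equation}

\section{The Cutoff Theorem}\label{sec:thm}

\begin{thm}\label{cutoff}
There is $\delta_0=\delta_0(d,R,\rho_*)>0$ with the following property. Suppose that, for each $N$, the rates satisfy \eqref{hyp} with $\delta\le\delta_0$ and are invariant under translations in the $d-1$ periodic directions. Then for every $s\ge2$
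\begin{align}
\limsup_{N\to\infty}D_N(t_N+sN^2)&\le Ce^{-cs},\label{up}\\
\liminf_{N\to\infty}D_N(t_N-sN^2)&\ge1-Ce^{-cs}.\label{low}
\end{align}
Furthermore, for all large $N$,
\begin{equation}\label{loc}
\Big|\frac{2\pi^2\,t_N}{d\,N^2\log N}-1\Big|\le\theta
\end{equation}
with $\theta=1/2$. The same holds with any prescribed $\theta>0$ if $\delta$ is small enough in terms of $\theta,d,R,\rho_*$.
\end{thm}

The proof is based on the next result, which needs no translation invariance.

\begin{thm}\label{lip}
If $\delta\le\delta_0(d,R,\rho_*)$, then for all $N$, $f$ and $t\ge0$
\begin{equation}\label{lipest}
\|P_tf\|\le4e^{-ct/N^2}\|f\|,\qquad [P_tf]\le C(1+t)^{-1/4}\|f\| .
\end{equation}
Moreover, if $\mu=P_t(\eta,\cdot)$ or $\mu=\bar\mu$,
\begin{equation}\label{var}
\mathrm{Var}_\mu(f)\le CN^d\|f\|^2 .
\end{equation}
\end{thm}

\section{The entropy production estimate}

For a probability $\mu$ on $\Omega$ let
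$$I_e(\mu)=\sum_\eta\big(\nabla_e\sqrt\mu\,(\eta)\big)^2 .$$
By the Schwarz inequality, $\sum_\eta|\nabla_e\mu|\le2\sqrt{I_e(\mu)}$. Notice that $I_e$ involves the law of the entire configuration, and not only a marginal around $e$.

\begin{prop}\label{entropy}
For every initial law, $z\in\La$, $1\le n\le N$ and $T\ge0$,
$$\int_0^T\sum_{e\subset B(z,3n)}I_e(\mu_s)\,ds\le C\big(n^d+Tn^{d-2}\big).$$
\end{prop}

\begin{proof}
Write $\mu=\mu_s$, which is positive for $s>0$, and $B_j=B(z,j)$ for $j\ge0$. Let $\mu^j$ be the marginal of $\mu$ outside $B_j$, and $\nu_j$ the Bernoulli measure on $B_j$ with profile $\varrho$. Put
$$q=\mu/\mu^j,\qquad F=q/\nu_j,\qquad h_j(s)=\sum_\eta\mu\log F .$$
Then $0\le h_j\le C|B_j|$ and $h_j'=\sum_\eta\mu\,L\log F$. We estimate the contribution of each term of \eqref{gen}.

(a) Consider a reservoir outside $B_j$, or a bond at distance larger than $R$ from $B_j$. The transition $\eta\to\eta'$ does not change the configuration in $B_j$, and its rate $r$ does not depend on it. Since $\log u\le u-1$, the contribution is at most $\sum_\eta\mu^j(\eta)r(\eta)\,(q(\eta')-q(\eta))=0$.

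(b) A reservoir at $x\in B_j$ contributes at most $\sum_\eta\mu^j\nu_j\,(\Pi_xF-F)=0$.

(c) For $e\subset B_j$ we have $|\nabla_e\log\nu_j|\le C/N$. By \eqref{parts} and $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$, the contribution is
$$-\frac12\sum_\eta c_e\,\nabla_e\mu\,\big(\nabla_e\log\mu-\nabla_e\log\nu_j\big)\le-I_e+\frac CN\sqrt{I_e}.$$

(d) For any other bond, $\log\nu_j$ contributes at most $C\sqrt{I_e}$. Since $\log u\le\sqrt u$, the contribution of $\log q$ is
$$\sum_{\eta:\,\mu(\eta)>\mu(\eta^e)}c_e\big(\mu(\eta)-\mu(\eta^e)\big)\log\frac{q(\eta^e)}{q(\eta)}
\le3\sqrt{I_e}\,\Big(\sum_\eta\mu^j(\eta)\,q(\eta^e)\Big)^{1/2}.$$
The last sum is at most $2$. Indeed $e$ has at most one endpoint in $B_j$. Once the value at this endpoint and the values outside $B_j$ are fixed, the sum of $q(\eta^e)$ over the remaining values is at most one.

Let $j(e)$ be the least $j$ with $e\subset B_j$. Case (d) occurs only for $j(e)-R-1\le j<j(e)$. The weight $a_e=n^{-1}\sum_{j\ge j(e)}\exp(-j/n)$ is comparable to $\exp(-j(e)/n)$, and so
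$$\frac d{ds}\,\frac1n\sum_{j\ge0}\exp(-j/n)\,h_j\le\sum_ea_e\Big(-I_e+\frac Cn\sqrt{I_e}\Big)\le-\frac12\sum_ea_eI_e+Cn^{d-2}.$$
The quantity differentiated on the left lies in $[0,Cn^d]$. We conclude by integrating in time.
\end{proof}

\section{The marked process}

We put $k=1$ or $k=2$ marks on the configuration. The state spaces are
$$\cX_1=\Omega\times\La,\qquad\cX_2=\{(\eta,y,y'):y\ne y',\ \eta(y)=\eta(y')\}.$$
A state is denoted by $\zeta$, and its configuration by $\eta$. An exchange $\zeta\to\zeta^{x,y}$ moves the marks together with the occupation numbers. With this convention $\nabla_e$ and \eqref{parts} make sense on $\cX_k$.

In the marked process $\zeta_s=(\eta_s,Y_s)$ or $(\eta_s,Y_s,Y_s')$, each bond is exchanged at rate $c_e(\eta)$, also when its two occupation numbers agree. A mark is removed when a reservoir resamples its site. Thus the marks do not influence $\eta_s$, and the occupation number under a mark does not change. Functions on $\cX_k$ are set equal to zero after a removal. We call $\cL$ the generator and put $\Gamma F=\cL F^2-2F\cL F$.

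Each exchange is a bijection of $\cX_k$, and the reservoirs only remove marks. Hence $L\sum F\ge\sum\cL F$ for $F\ge0$, where the sums run over the positions of the marks. This gives
\begin{equation}\label{super}
\frac d{ds}\sum_\zeta\mu_s(\eta)F(\zeta)\ge\sum_\zeta\mu_s(\eta)\,\cL F(\zeta),\qquad F\ge0 .
\end{equation}

Given $f$, define $u_t(\eta,y)=f_t(\eta^y)-f_t(\eta)$. Comparing $Lf_t(\eta^y)-Lf_t(\eta)$ with $\cL u_t$ term by term, we find
\begin{equation}\label{equ}
\partial_tu_t=\cL u_t+S_t,\qquad S_t(\eta,y)=\sum_e\big(c_e(\eta^y)-c_e(\eta)\big)\nabla_ef_t(\eta^y).
\end{equation}
For $k=1$ put $v_t=u_t$. For $k=2$ put
$$v_t(\eta,y,y')=u_t(\eta,y)-u_t(\eta,y'),\qquad S_t(\eta,y,y')=S_t(\eta,y)-S_t(\eta,y').$$
Then $\partial_tv_t=\cL v_t+S_t$, provided for $k=2$ that no mark is in $\partial\La$. If $\eta(y)=\eta(y')$, the configurations $\eta^y$ and $\eta^{y'}$ differ by an exchange, so that
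\begin{equation}\label{spread}
|u_t(\eta,y)-u_t(\eta,y')|\le[f_t]\sqrt{|y-y'|}.
\end{equation}

Let $\Phi_t(\zeta,e)$ be the sum of $|\nabla_ef_t(\eta^y)|$ over the marks $y$ with $1\le\mathrm{dist}(y,e)\le R$. The term of $S_t$ indexed by $e$ is odd under $\zeta\to\zeta^e$. Therefore, for any function $h$ on $\cX_k$,
\begin{equation}\label{source}
\Big|\sum_\zeta h\,S_t\Big|\le\delta\sum_{\zeta,e}|\nabla_eh|\,\Phi_t .
\end{equation}

In the rest of this section we fix
$$z\in\La,\qquad R+2\le n\le N,\qquad M\ge1,\qquad T\le\min\{t,Mn^2\},$$
and we set $B=B(z,n)$. If $k=2$ we assume that $B(z,3n)\cap\partial\La=\emptyset$. Let $\omega$ be the supremum of $|v_{t-s}(\zeta)|$ over $s\le T$ and over the states with all marks in $B(z,3n)$. We say that $e$ is \emph{near} $\zeta$ if $e\subset B(y,R+1)$ for some mark $y$. Let $\chi(\zeta)$ be the product over the marks of
$$\min\Big\{1,\Big(2-\frac{|y-z|-1}n\Big)_+\Big\}.$$
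This factor equals one on $B(z,n+1)$ and vanishes outside $B(z,2n)$.

\subsection{The Caccioppoli inequality}

\begin{prop}\label{cacc}
If $\delta\le c$, then for every initial law
$$\int_0^T\sum_\zeta\mu_s(\eta)\chi(\zeta)^2\Big(\Gamma v_{t-s}(\zeta)+\sum_e\Phi_{t-s}(\zeta,e)^2\Big)ds\le CMn^{dk}\omega^2 .$$
\end{prop}

\begin{proof}
We omit the time indices. Put $\psi=\sqrt\mu\,\chi$ and
$$\cE=\sum_\zeta\psi^2\,\Gamma v,\qquad\cD=\sum_{\zeta,e}\psi^2\Phi^2,\qquad\cJ=\sum_\zeta\sum_{e\text{ near }\zeta}(\nabla_e\psi)^2,$$
$$\cK=n^{d(k-1)}\sum_{e\subset B(z,3n)}\big(I_e+n^{-2}\big).$$
By Proposition \ref{entropy}, $\int_0^T\cK\,ds\le CMn^{dk}$. Only bonds in $B(z,3n)$ contribute to $\cJ$. For given $\eta$ and $e$, at most $Cn^{d(k-1)}$ positions of the marks contribute. Since $|\nabla_e\chi|\le C/n$, we get $\cJ\le C\cK$.

We first show that
\begin{equation}\label{DE}
\cD\le C\cE+C\omega^2\cK .
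\end{equation}
Consider a nonzero term $|\nabla_ef(\eta^y)|$ of $\Phi(\zeta,e)$, with $\chi(\zeta)>0$. Write $e=\{a,b\}$ with $\eta(a)\ne\eta(y)=\eta(b)$. In the state $\tilde\zeta=\zeta^{y,a}$ the mark has moved from $y$ to $a$, and the configuration satisfies $\tilde\eta^a=\eta^y$ and $\tilde\eta(a)=\tilde\eta(b)$. It follows that $\nabla_ev(\tilde\zeta)$ equals $\nabla_ef(\eta^y)$, or twice this number if the other mark is at $b$. Hence
$$\psi(\zeta)^2|\nabla_ef(\eta^y)|^2\le2\psi(\tilde\zeta)^2|\nabla_ev(\tilde\zeta)|^2+8\omega^2\big(\psi(\zeta)-\psi(\tilde\zeta)\big)^2 .$$
The exchange of $y$ and $a$ is a product of at most $2d(R+1)$ bond exchanges along a shortest path from $y$ to $a$. Each of them is near the state to which it is applied. When we sum over $\zeta,y,e$, each pair of a state and a bond is used at most $C$ times. This proves \eqref{DE}.

Next, by \eqref{super} and the equation for $v$,
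\begin{equation}\label{deriv}
\frac d{ds}\sum_\zeta\psi^2v^2\ge\cE+\sum_{\zeta,e}\mu\,c_e\,\nabla_e(\chi^2)\,v(\zeta^e)^2-2\sum_\zeta\psi^2v\,S .
\end{equation}
In the second term only the bonds that contain a mark appear. Write $v(\zeta^e)^2=v(\zeta)v(\zeta^e)+v(\zeta^e)\nabla_ev$. The function $c_e\nabla_e(\chi^2)v(\zeta)v(\zeta^e)$ is odd, so by \eqref{parts} its contribution is bounded in absolute value by
$$C\omega^2n^{d(k-1)}\sum_{e\subset B(z,3n)}n^{-1}\sqrt{I_e}\le C\omega^2\cK .$$
Since $|\nabla_e(\chi^2)|\le C\chi/n+C/n^2$, the other part is bounded by $C\omega\sqrt{\cE\cK}+C\omega^2\cK$.

For the last term of \eqref{deriv} we use \eqref{source}, the symmetry $\Phi(\zeta^e,e)=\Phi(\zeta,e)$, and
$$|\nabla_e(\psi^2v)|\le\psi^2|\nabla_ev|+\omega\,|\nabla_e\psi|\,\big(\psi(\zeta)+\psi(\zeta^e)\big).$$
Together with \eqref{DE} they give
$$\Big|\sum_\zeta\psi^2v\,S\Big|\le C\delta\big(\sqrt\cE+\omega\sqrt\cJ\big)\sqrt\cD\le C\delta\big(\cE+\omega^2\cK\big).$$
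For small $\delta$ the right side of \eqref{deriv} is therefore at least $\cE/2-C\omega^2\cK$. We integrate, using $0\le\sum\psi^2v^2\le Cn^{dk}\omega^2$, and apply \eqref{DE} once more.
\end{proof}

\subsection{The evolution of spread marks}

We call the marked process \emph{admissible} if $\eta_0$ is deterministic, the marks start in $B$, and each initial position of the $k$ marks has probability at most $Mn^{-dk}$. Let $\tau$ be the first time at which a mark leaves $B$ or is removed, and let
$$m_s(\zeta)=\bP(\zeta_s=\zeta,\ \tau>s).$$
We denote by $p^B_s$ the semigroup of the walk generated by $\Delta$ and killed outside $B$.

\begin{prop}\label{marks}
Let $\delta\le c$. An admissible process has the following properties.
\begin{enumerate}
\item[(i)] $m_s(\zeta)\le Mn^{-dk}\mu_s(\eta)$.
\item[(ii)] For $s\le T$,
$\ |\bE\,v_t(\zeta_0)-\bE\,v_{t-s\wedge\tau}(\zeta_{s\wedge\tau})|\le C_M\delta\,\omega$.
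\item[(iii)] If $k=1$ and $|Y_0-z|\le\sqrt T$, the probability that the mark reaches $\La\setminus B$ by time $T$ is at most $CT/n^2+C_M\delta$.
\item[(iv)] Let $k=1$, $|G|\le1$ on $\Omega$ and $|\varphi|\le1$ on $B$. If $B\cap\partial\La=\emptyset$, then
$$\Big|\bE\big[G(\eta_T)\varphi(Y_T);\tau>T\big]-\bE\big[G(\eta_T)\big]\,\bE\big[p^B_T\varphi(Y_0)\big]\Big|\le C_M\big(\delta+n^{-d/2}\big).$$
If $G=1$, the left side is at most $C_M\delta$ for every $B$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{super}, the restriction of $\mu_s(\eta)$ to the states with marks in $B$ is a supersolution of the forward equation solved by $m_s$. This proves (i).

Put $g=m_s/\mu_s$ and $g_*=Mn^{-dk}$. Using \eqref{super} with $F=g^2$, we get
$$\frac d{ds}\sum_\zeta\mu g^2\le\sum_\zeta\mu\,\big(2g\cL g-\cL g^2\big)=-\sum_\zeta\mu\,\Gamma g .$$
Since $\sum\mu g^2\le g_*$, it follows that $\int_0^T\sum_{\zeta,e}\mu(\nabla_eg)^2ds\le2g_*$. Now
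$$|\nabla_em|\le\mu|\nabla_eg|+g_*|\nabla_e\mu| ,$$
and $\nabla_em(\zeta)\ne0$ only if $\chi(\zeta)=\chi(\zeta^e)=1$. Let $U_s(\zeta,e)\ge0$ be invariant under $\zeta\to\zeta^e$ and vanish unless $e$ is near $\zeta$. The Schwarz inequality and Proposition \ref{entropy}, with the count of positions used for $\cJ$, give
\begin{equation}\label{pair}
\int_0^T\sum_{\zeta,e}|\nabla_em_s|\,U_s\,ds\le C_M\Big(n^{-dk}\int_0^T\sum_{\zeta,e}\mu_s\,\chi^2\,U_s^2\,ds\Big)^{1/2}.
\end{equation}

By Dynkin's formula, the difference in (ii) is $\int_0^s\sum_\zeta m_{s'}S_{t-s'}\,ds'$. So (ii) follows from \eqref{source}, \eqref{pair} and Proposition \ref{cacc}.

If $\varphi$ depends only on the mark, then
$$\cL\varphi=\Delta\varphi+\sum_{e\ni y}(c_e-1)\nabla_e\varphi ,$$
and each term of the sum is odd. For (iii) take $\varphi(y)=n^{-2}\sum_i|y_i-z_i|^2$. This function satisfies $\Delta\varphi\le2d/n^2$. It is at least one outside $B$, and its gradient is at most $C/n$ on $B(z,3n)$. By Dynkin's formula, \eqref{parts} and \eqref{pair}, we get $\bE\varphi(Y_{T\wedge\tau})\le3dT/n^2+C_M\delta$, which proves (iii).

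For (iv) put $G_s=P_{T-s}G$ and $\varphi_s=p^B_{T-s}\varphi$, extended by zero outside $B$. The martingale formula for the variance and the energy identity for the heat equation give
\begin{equation}\label{energies}
\int_0^T\sum_{\eta,e}\mu_s(\nabla_eG_s)^2ds\le2,\qquad\int_0^T\sum_{y}\sum_{e\ni y}(\nabla_e\varphi_s(y))^2ds\le|B| .
\end{equation}
For $y\in B$ we have
$$(\partial_s+\cL)(G_s\varphi_s)=\sum_{e\ni y}\Big(G_s\,(c_e-1)\nabla_e\varphi_s+c_e\nabla_eG_s\,\nabla_e\varphi_s\Big).$$
We integrate against $m_s$ and sum the first term by parts. The left side of (iv) is then at most
$$\int_0^T\sum_{\zeta,e}\big(\delta\,|\nabla_em_s|+2m_s|\nabla_eG_s|\big)\,|\nabla_e\varphi_s|\,ds .$$
By \eqref{pair} and \eqref{energies} the first part is at most $C_M\delta$. The second vanishes if $G=1$. In general, by (i) and \eqref{energies}, it is at most $CMn^{-d}|B|^{1/2}$.
\end{proof}

\section{The H\"older estimate}

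\begin{prop}\label{holder}
For every $\ve>0$ there are $\Theta<\infty$ and $\delta_1>0$, independent of $N$, with the following property. If $\delta\le\delta_1$ and $t\ge\Theta r^2$, every move of size $r$ changes $f_t$ by at most
$$\ve H\sqrt r,\qquad\text{where}\quad H=\sup_{t-\Theta r^2\le s\le t}[f_s].$$
\end{prop}

\begin{proof}
We distinguish four cases. In the first and the third we take a large integer $K$ and put
$$\ell=\lfloor r/K^2\rfloor,\qquad T=K^8r^2,\qquad n=\min\{K^6r,N\}.$$
In each case $\delta$ is chosen last.

\smallskip
\emph{1. Flips.} Let $r=\dep(x)$. Since $|u_t(\eta,x)|$ does not depend on $\eta(x)$, we may assume that at least half of the sites of $B(x,\ell)$ have the value $\eta(x)$. We start a mark uniformly on these sites. The process is admissible with $z=x$ and $M=C_K$, and $\omega\le2H\sqrt n$. By \eqref{spread} and Proposition \ref{marks}(ii)--(iv),
$$|u_t(\eta,x)|\le H\sqrt\ell+2H\sqrt n\,\big(CK^{-4}+C_K\delta\big)+H\,\bE\big[p^B_T\sqrt\dep\,(Y_0)\big].$$
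Here we used that $\La\setminus B$ is empty when $n=N$. The function $\dep$ is superharmonic for $\Delta$, and the walk started at $y$ survives up to time $T$ with probability at most $C\dep(y)/\sqrt T$. By the Schwarz inequality, $p^B_T\sqrt\dep\,(Y_0)\le CrT^{-1/4}$. Hence
$$|u_t(\eta,x)|\le\big(C/K+C_K\delta\big)H\sqrt r .$$

\smallskip
\emph{2. Exchanges close to the reservoirs.} Fix any $\lambda<\infty$, and let $|x-y|=r$ and $\dep(x)\le\lambda r$. A nontrivial exchange of $x$ and $y$ consists of two flips of size at most $(\lambda+1)r$. We apply the first case with $\ve/(2\sqrt{\lambda+1})$ in place of $\ve$.

\smallskip
\emph{3. Long exchanges in the bulk.} Let $r\ge10K^2$. Suppose first that $|x-y|\le r$ and $\dep(x)>3K^6r+1$. Suppose also that some value $\sigma\in\{0,1\}$ is taken on at least a quarter of $B(x,\ell)$ and on at least a quarter of $B(y,\ell)$. We claim that
\begin{equation}\label{bulk}
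|f_t(\eta^{x,y})-f_t(\eta)|\le\big(C/K+C_K\delta+C_Kr^{-d/2}\big)H\sqrt r .
\end{equation}
This is clear if $|x-y|\le2\ell$ or $\eta(x)=\eta(y)$. Otherwise the left side equals $|v_t(\eta_0,x,y)|$, where $\eta_0$ is $\eta$ with the values at $x$ and $y$ set to $\sigma$. We start two marks independently and uniformly on the sites with value $\sigma$ in the two balls. By \eqref{spread} this costs $2H\sqrt\ell$. The process, and each of the two processes with one mark, is admissible with $z=x$ and $M=C_K$. We have $\omega\le CK^3H\sqrt r$ and $\bP(\tau\le T)\le CK^{-4}+C_K\delta$. By Proposition \ref{marks}(ii), it remains to bound $\bE[v_{t-T}(\zeta_T);\tau>T]$.

Divide $B$ into at most $C_K$ boxes $B_j$ of diameter at most $\ell$, and order the sites. Let $a_j(\xi)$ and $a(\xi)$ be the first sites of $B_j$ and of $B$ where the configuration $\xi$ has the value $\sigma$. Put
$$G_j(\xi)=u_{t-T}(\xi,a_j(\xi))-u_{t-T}(\xi,a(\xi)),$$
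and $G_j(\xi)=0$ if $B_j$ contains no such site. Then $|G_j|\le CK^3H\sqrt r$, and on $\{\tau>T\}$
$$\Big|v_{t-T}(\zeta_T)-\sum_jG_j(\eta_T)\big(\mathbf 1_{B_j}(Y_T)-\mathbf 1_{B_j}(Y_T')\big)\Big|\le2H\sqrt\ell .$$
In the term with $Y_T$ we replace $\tau$ by the exit time of $Y$, and likewise for $Y'$. This costs $CK^3H\sqrt r\,\bP(\tau\le T)$. By Proposition \ref{marks}(iv), the expectation that remains is at most $CK^3H\sqrt r$ times
$$\bE\sum_w\big|p^B_T(Y_0,w)-p^B_T(Y_0',w)\big|+C_K\big(\delta+n^{-d/2}\big).$$
The sum is at most $Cr/\sqrt T+CT/n^2\le CK^{-4}$, by the gradient and exit estimates for the simple random walk. This proves \eqref{bulk}.

Now let $\eta$ be arbitrary, $|x-y|=r$ and $\dep(x)>4K^6r$. If the densities of $\eta$ in $B(x,\ell)$ and $B(y,\ell)$ are on the same side of $1/2$, then \eqref{bulk} applies. If not, a shortest path from $x$ to $y$ contains a site $w$ such that the density in $B(w,\ell)$ is within $1/(2\ell+1)$ of $1/2$. Write the transposition as $(x\,y)=(x\,w)(w\,y)(x\,w)$. The intermediate configurations differ from $\eta$ in at most three sites, and $\ell\ge10$. So \eqref{bulk} applies to each of the three exchanges.

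We choose $K$ large, then $r_0$ large, and we use the second case with $\lambda=4K^6$. This proves the proposition for all exchanges of size $r\ge r_0$.

\smallskip
\emph{4. Short exchanges.} An exchange of size less than $r_0$ is a product of at most $2dr_0$ bond exchanges. It is thus enough to treat a bond $\{x,y\}$, with an arbitrarily small $\ve$. Let $T$ now be a large integer, and let $\delta\le1/T$. By the second case we may assume $\dep(x)>T+1$.

We must bound $v_t(\eta,x,y)$ for $\eta(x)=\eta(y)$. Start the marks at $x$ and $y$, and let each of them evolve until its own removal. Since $|S|\le C\delta H$, equation \eqref{equ} gives
$$|v_t(\eta,x,y)-\bE V|\le C\delta TH,\qquad V=u_{t-T}(\eta_T,Y_T)-u_{t-T}(\eta_T,Y'_T).$$
Regard a removal as a jump to depth zero, and let $Z,Z'$ be the lengths of the displacements of the two marks. Then $V^2\le H^2(1+Z+Z')$. Each displacement is a martingale with bounded jump rates, plus a drift of at most $C\delta$. Hence $\bE V^2\le CH^2\sqrt T$.

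The variable $V$ changes sign when the marks are interchanged. By the Schwarz inequality, $|\bE V|^2\le\mathsf h\,\bE V^2$, where $\mathsf h$ is the squared Hellinger distance between the laws of $(\eta_T,Y_T,Y'_T)$ and $(\eta_T,Y'_T,Y_T)$. Proposition \ref{labels} in Appendix A gives $\mathsf h\le CT^{-1}\log T+C_T\delta$. Therefore
$$|v_t(\eta,x,y)|\le\big(CT^{-1/4}\sqrt{\log T}+C_T\sqrt\delta\big)H ,$$
and we choose $T$ large and then $\delta$ small.
\end{proof}

\section{The Lipschitz estimate}

\begin{prop}\label{repr}
Let $A\ge1$, $0<T\le AN^2$, and let $K\ge R+2$ be an integer. Put $r=\min\{\lceil\sqrt T\rceil,N\}$ and $n=\min\{Kr,N\}$. For every $\eta$ and $x$ there is an admissible process with one mark in $B(x,n)$, with $M=C_{A,K}$, $\eta_0\in\{\eta,\eta^x\}$ and $|Y_0-x|\le r/K^2$, such that for all $s\le T$
\begin{equation}\label{rep}
\big|u_T(\eta_0,x)-\bE[u_{T-s}(\zeta_s);\tau>s]\big|\le\frac2K(1+T)^{1/4}[f_T]+\Big(\frac C{K^2}+C_{A,K}\delta\Big)\sup_{t\le T}\|f_t\| .
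\end{equation}
\end{prop}

\begin{proof}
Choose $\eta_0$ so that $\eta_0(x)$ is a majority value in $B(x,\lfloor r/K^2\rfloor)$, and start the mark uniformly on the sites of this ball with that value. The first term on the right comes from \eqref{spread}. The second comes from Proposition \ref{marks}(ii) and (iii), since either $B=\La$ or $T/n^2\le K^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lip}]
For $A\ge1$ put
$$X=\sup_{t\le AN^2}\|f_t\|,\qquad X'=\sup_{t\le AN^2}(1+t)^{1/4}[f_t].$$
Take $\Theta$ from Proposition \ref{holder} with $\ve=1/4$, and consider a move of size $r$. If $t\ge2\Theta r^2$, it changes $f_t$ by at most $\frac12X'(1+t)^{-1/4}\sqrt r$. If not, it changes $f_t$ by at most $2X$, and $1+t\le(1+2\Theta)r^2$. Thus $X'\le\max\{X'/2,\,C_1X\}$, that is $X'\le C_1X$, with $C_1$ independent of $A$.

Fix $A=(4C_1)^4$. For $K$ large and then $\delta$ small, \eqref{rep} with $s=T$ gives $X\le\|f\|+X/2$. Hence $X\le2\|f\|$ and $X'\le2C_1\|f\|$. At $t=AN^2$ we obtain
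$$\|f_t\|\le\sqrt N\,[f_t]\le2C_1A^{-1/4}\|f\|=\tfrac12\|f\| .$$
Both bounds in \eqref{lipest} now follow from the semigroup property.

If $e$ contains $y$ and $\eta^e\ne\eta$, then $\nabla_eu(\eta,y)=-\nabla_ef(\eta)$. The removal of a mark at $y\in\partial\La$ contributes $u(\eta,y)^2$ to $\Gamma u$. Therefore $Lf^2-2fLf\le\sum_y\Gamma u(\cdot,y)$, and
$$\mathrm{Var}_{P_t(\eta,\cdot)}(f)=\int_0^t\mu_s\big(Lf_{t-s}^2-2f_{t-s}Lf_{t-s}\big)\,ds\le\int_0^t\sum_{\zeta\in\cX_1}\mu_s\,\Gamma u_{t-s}\,ds .$$
We divide $[0,t]$ into intervals of length $N^2$ and a remainder. On each we apply Proposition \ref{cacc} with $n=N$, for which $\chi=1$. By \eqref{lipest} the bounds are summable and give \eqref{var}. For $\bar\mu$ we let $t\to\infty$.
\end{proof}

We record two consequences. By duality,
\begin{equation}\label{contr}
W(\mu P_s,\bar\mu)\le4e^{-cs/N^2}W(\mu,\bar\mu),\qquad w_N(t+s)\le4e^{-cs/N^2}w_N(t).
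\end{equation}
Also, the right side of \eqref{rep} is at most
\begin{equation}\label{reperr}
\big(C/K+C_{A,K}\delta\big)\|f\| .
\end{equation}

\section{The upper bound}

From now on we work under the assumptions of Theorem \ref{cutoff}, and $N$ is large. The estimate \eqref{contr} implies convergence in total variation only when $w_N\ll1$. We have to show that $w_N\ll N^{d/2}$ is enough.

\subsection{The stationary profile}

\begin{prop}\label{profile}
If $\delta\le c$, then $\rho_*/2\le\bar\mu(\eta(x))\le1-\rho_*/2$ for all $x$.
\end{prop}

\begin{proof}
By translation invariance, $\bar\mu(\eta(x))=\rho(x_1)$ depends only on $x_1$. Stationarity then implies that the mean current $J$ is the same through all bonds parallel to $\be_1$ and through the reservoirs. Put $\rho(0)=\rho_-$ and $\rho(N+1)=\rho_+$. We have
$$J=\rho(i)-\rho(i+1)+\alpha_i,\qquad0\le i\le N .$$
Here $\alpha_0=\alpha_N=0$, and otherwise $\alpha_i=\bar\mu\big[(c_e-1)(\eta(x)-\eta(x+\be_1))\big]$, with $e=\{x,x+\be_1\}$ and $x_1=i$. By \eqref{parts}, $|\alpha_i|\le\delta\sqrt{I_e(\bar\mu)}$.

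Proposition \ref{entropy} with $n=N$ and $T=N^2$ gives $\sum_eI_e(\bar\mu)\le CN^{d-2}$. So the sum of $I_e$ along one line parallel to $\be_1$ is at most $C/N$, and $\sum_i|\alpha_i|\le C\delta$. Thus $\rho$ is within $C\delta$ of the linear interpolation between $\rho_-$ and $\rho_+$.
\end{proof}

\subsection{The smoothing estimate}

For $N^{-1/4}\le\gamma\le1/2$ put $h=\lceil\gamma N\rceil$ and $\ell=\lfloor\gamma^3N\rfloor$. Divide $\La$ into boxes $Q$ whose sides contain between $\ell$ and $2\ell$ sites. Let $\eta(Q)$ be the number of particles in $Q$, and define
$$\Psi_\gamma(\eta)=\sum_Q\frac{|\eta(Q)-\bar\mu(\eta(Q))|}{|Q|},\qquad\Xi_\gamma=\frac1{N^2}\int_0^{N^2}P_s\Psi_\gamma\,ds .$$
By Theorem \ref{lip},
\begin{equation}\label{Xi}
\|\Xi_\gamma\|\le C\gamma^{-3d}N^{-d},\qquad\bar\mu(\Xi_\gamma)\le C\gamma^{-6d}N^{-d/2}.
\end{equation}

\begin{prop}\label{smooth}
Let $|f|\le1$ and $T\le N^2$. For every initial configuration $\eta_0$,
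$$\frac1{N^{d+2}}\int_0^T\sum_y\bE\,|u_{T-s}(\eta_s,y)|\,ds\le C\big(\sqrt\gamma+\Xi_\gamma(\eta_0)\big)\|f\|+C\gamma^{-3d}N^{-d/2}.$$
\end{prop}

\begin{proof}
Call $\eta$ \emph{regular} if its density in every box lies in $[\rho_*/4,1-\rho_*/4]$. By Proposition \ref{profile}, every other configuration has $\Psi_\gamma\ge\rho_*/4$. These configurations therefore contribute at most $C\,\Xi_\gamma(\eta_0)\|f\|$.

Fix $s$, and write $g=f_{T-s}$, $u=u_{T-s}$ and $F(\eta,w)=g(\eta^w)$. Let $Q(y)$ be the box that contains $y$. For regular $\eta$ and $\sigma\in\{0,1\}$, let $U(y)$ be the value of $u(\eta,\cdot)$ at the first site of $Q(y)$ with value $\sigma$. If $y_1\le h$, then $|U(y)|\le[g]\sqrt{2h}$. Moving towards the left reservoir by steps of length $h$, we get
$$\sum_y|U(y)|\le N^d[g]\sqrt{2h}+\frac Nh\sum_{y:\,y_1>h}|U(y)-U(y-h\be_1)| .$$
There are at least $c\ell^{3d}$ triples $w,a\in Q(y)$, $b\in Q(y-h\be_1)$ with $\eta(w)=\eta(b)=\sigma\ne\eta(a)$. For each of them $(\eta^w)^{a,b}=(\eta^b)^{w,a}$. So, with $\zeta=(\eta,w)$,
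$$|U(y)-U(y-h\be_1)|\le3[g]\sqrt{2\ell}+|F(\zeta^{a,b})-F(\zeta)| .$$
We average over the triples, sum over $\sigma$ and use \eqref{spread}. This gives
\begin{equation}\label{tele}
\sum_y|u(\eta,y)|\le CN^{d+1/2}\sqrt\gamma\,[g]+\frac{CN}{h\ell^{3d}}\sum_{y,w,a,b}|F(\zeta^{a,b})-F(\zeta)| ,
\end{equation}
where now we drop the conditions on the values at $w,a,b$. By \eqref{lipest}, the time integral of the first term is at most $CN^{d+2}\sqrt\gamma\,\|f\|$.

Write the exchange of $a$ and $b$ as a product of $p\le Ch$ bond exchanges $e_1,\dots,e_p$ along a shortest path, chosen in a translation covariant way. Let $\zeta^{(0)}=\zeta,\dots,\zeta^{(p)}$ be the successive states, and $\eta^{(i)}$ their configurations. If $\mu_s(\eta^{(i)})\ge\mu_s(\eta)/4$ for all $i$, then
$$\mu_s(\eta)\,|F(\zeta^{a,b})-F(\zeta)|\le4\sum_i\mu_s(\eta^{(i-1)})\,|\nabla_{e_i}F(\zeta^{(i-1)})| .$$
Otherwise
$$\mu_s(\eta)\le4p\sum_i\big(\nabla_{e_i}\sqrt{\mu_s}\,(\eta^{(i-1)})\big)^2,$$
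and we use $|F(\zeta^{a,b})-F(\zeta)|\le8\|f\|$. For fixed $a-y$ and $b-y$ the paths are translates of each other. Hence each bond occurs at most $Ch\ell^{2d}$ times as $y,a,b$ vary. The expectation of the last term of \eqref{tele} is thus at most
\begin{equation}\label{two}
CNh\,\|f\|\sum_eI_e(\mu_s)+CN\ell^{-d}\sum_{\zeta,e}\mu_s\,|\nabla_eF| .
\end{equation}
By Proposition \ref{entropy}, the time integral of the first term is at most $C\gamma N^{d+2}\|f\|$.

For the second term we use $F=u+g$ and $|u|\le2$. Proposition \ref{cacc} with $n=N$ and the first bound in \eqref{energies} give
$$\int_0^T\sum_{\zeta,e}\mu_s\,(\nabla_eF)^2\,ds\le CN^d .$$
By the Schwarz inequality, the time integral of the second term of \eqref{two} is at most $CN\ell^{-d}N^{3d/2+1}\le C\gamma^{-3d}N^{d/2+2}$.
\end{proof}

\subsection{Proof of the upper bound}

For $1\le j\le J=\lceil d\log_2N\rceil$ put
$$T_j=N^2/j^2,\qquad\gamma_j=c_0\,j^{-2d-4},\qquad\Xi_j=\Xi_{\gamma_j}.$$
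Apply Proposition \ref{repr} with $A=1$ and $T=T_j$, choosing $K$ and $\delta$ so that \eqref{reperr} is at most $\|f\|/4$. We have $n\ge N/j$. We average \eqref{rep} over $s\in[0,T_j]$ and use Propositions \ref{marks}(i) and \ref{smooth}. If the constant $c_0$ is small, we obtain
\begin{equation}\label{step}
|P_{T_j}f(\eta^x)-P_{T_j}f(\eta)|\le\tfrac12\|f\|+C_2\,j^{C_2}N^{-d/2}
\end{equation}
with some $C_2\ge1$, whenever $|f|\le1$ and $\Xi_j(\eta),\Xi_j(\eta^x)\le\sqrt{\gamma_j}$.

Let $\mathcal G_j=\{\Xi_j\le N^{-d/4}\}$. We claim that the restriction of $P_{T_j}f$ to $\mathcal G_j$ is Lipschitz for the Hamming distance, with constant equal to the right side of \eqref{step}. For two configurations at distance at least $2N^{d/2}$, this follows from $|f|\le1$. For closer ones, \eqref{Xi} shows that $\Xi_j\le\sqrt{\gamma_j}$ along a geodesic between them, because $1/\gamma_j$ is at most a power of $\log N$. Then \eqref{step} applies to each step of the geodesic.

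A Lipschitz function on a subset of a metric space, with values in $[-1,1]$, extends to the whole space with the same Lipschitz constant and the same bound. Given $|f|\le1$, we can therefore define $f^{(J)}=f,f^{(J-1)},\dots,f^{(0)}$, all bounded by one, such that
$$f^{(j-1)}=P_{T_j}f^{(j)}\ \text{ on }\mathcal G_j,\qquad\|f^{(j-1)}\|\le\tfrac12\|f^{(j)}\|+C_2\,j^{C_2}N^{-d/2}.$$
Since $\|f^{(J)}\|\le2$, it follows that $\|f^{(0)}\|\le CN^{-d/2}$.

Let $\mu$ satisfy $W(\mu,\bar\mu)\le4N^{d/2}$. By \eqref{contr}, \eqref{Xi} and the Markov inequality,
$$\mu P_s(\mathcal G_j^c)\le C\gamma_j^{-6d}N^{-d/4}\qquad\text{for all }s\ge0 .$$
Put $T_*=\sum_jT_j\le2N^2$. Replacing $P_{T_j}f^{(j)}$ by $f^{(j-1)}$ for one $j$ at a time, we get
$$|\mu(P_{T_*}f)-\mu(f^{(0)})|\le CN^{-d/4}(\log N)^C .$$
The same bound holds for $\bar\mu$. Hence
$$\|\mu P_{2N^2}-\bar\mu\|_{TV}\le CN^{-d/2}\,W(\mu,\bar\mu)+CN^{-d/4}(\log N)^C .$$
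We take $\mu=P_t(\eta,\cdot)$ with $t=t_N+(s-2)N^2$. Then \eqref{contr} gives \eqref{up}.

\section{The lower bound}

\subsection{The cutoff time}

We first prove \eqref{loc}. The principal eigenfunction of $-\Delta$ is $\phi(y)=\sin(\pi y_1/(N+1))$, with eigenvalue $\lambda_1=2-2\cos(\pi/(N+1))$. All other eigenvalues are at least $2\lambda_1$. Let $A\ge1$ and put
$$T=AN^2,\qquad q=e^{-\lambda_1T},\qquad q_0=e^{-\pi^2A}.$$
For large $N$ we have $q_0\le q\le2q_0$. The Fourier expansion of the heat kernel gives a constant $C_0\ge1$, independent of $A$, such that
\begin{equation}\label{heat}
e^{T\Delta}1\le C_0q,\qquad\|e^{T\Delta}g\|_1\le C_0\big(q\,|\langle\phi,g\rangle|+q^2\|g\|_1\big).
\end{equation}
The scalar product and the norm refer to the counting measure on $\La$.

We apply Proposition \ref{repr} with $s=T$; here $n=N$ and $B=\La$. By Proposition \ref{marks}(iv), $\bP(\tau>T)\le C_0q+C_{A,K}\delta$. For $K$ large and $\delta$ small we get $\|P_Tf\|\le3C_0q_0\|f\|$, and so $w_N(jT)\le N^d(3C_0q_0)^j$. For large $A$ this yields
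\begin{equation}\label{tup}
\limsup_{N\to\infty}\frac{t_N}{N^2\log N}\le\frac d{2\big(\pi^2-A^{-1}\log(3C_0)\big)} .
\end{equation}

For the opposite bound, consider the laws at time $jT$ of the processes started from the full and from the empty configuration. Let $W_j$ be their Wasserstein distance and $g_j$ the difference of their mean profiles. Put $a_j=\langle\phi,g_j\rangle$ and $b_j=\|g_j\|_1$. We claim that, for any $\ve>0$ and for $\delta$ small in terms of $A$ and $\ve$,
\begin{equation}\label{rec}
\|g_{j+1}-e^{T\Delta}g_j\|_1\le\ve W_j,\qquad W_{j+1}\le\ve W_j+4b_j+C_\ve N^{d/2}.
\end{equation}

For the first inequality take $f(\eta)=\langle\varphi,\eta\rangle$ with $|\varphi|\le1$, so that $u_0(\eta,y)=(1-2\eta(y))\varphi(y)$. Theorem \ref{lip} for $\delta=0$ shows that $e^{T\Delta}\varphi$ varies by at most $C/K$ over distances $N/K^2$. Propositions \ref{repr} and \ref{marks}(iv) then give
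$$\big\|P_Tf-\langle e^{T\Delta}\varphi,\cdot\,\rangle\big\|\le C/K+C_{A,K}\delta\le\ve ,$$
and the inequality follows by duality.

For the second, let $\|f\|\le1$, and divide $\La$ into $C_\ve$ boxes $Q$ of diameter at most $c\ve^2N$. By \eqref{lipest}, an exchange inside a box changes $f_T$ by at most $\ve$, and a flip by at most $4$. Pairing the discrepancies of opposite sign in each box, we get
$$|f_T(\eta)-f_T(\eta')|\le\ve\|\eta-\eta'\|_1+4\sum_Q|\eta(Q)-\eta'(Q)| .$$
We integrate with respect to an optimal coupling of the two laws, and apply \eqref{var} to $\eta(Q)$ and $\eta'(Q)$. This proves \eqref{rec}.

Take $A$ so large that $12C_0q_0\le1$, and put $\kappa=52C_0/q_0$ and $\ve=q_0/(2\kappa)$. Since $a_0\ge N^d/2$ and $b_0=W_0=N^d$, the inequalities
\begin{equation}\label{cone}
b_j\le6C_0\,a_j,\qquad W_j\le\kappa\,a_j
\end{equation}
hold for $j=0$. Suppose that they hold for $j$ and that $a_j\ge C_\ve N^{d/2}$. Then \eqref{heat} and \eqref{rec} give
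$$a_{j+1}\ge qa_j/2,\qquad b_{j+1}\le3C_0\,qa_j,\qquad W_{j+1}\le26C_0\,a_j ,$$
so that \eqref{cone} holds for $j+1$. Thus $a_j\ge\frac12N^d(q_0/2)^j$ as long as the right side exceeds $C_\ve N^{d/2}$. On the other hand, if $jT\ge t_N$, then $a_j\le2w_N(jT)\le8N^{d/2}$ by \eqref{contr}. We conclude that
\begin{equation}\label{tlow}
\liminf_{N\to\infty}\frac{t_N}{N^2\log N}\ge\frac d{2\big(\pi^2+A^{-1}\log2\big)} .
\end{equation}
For $A$ large in terms of $\theta$, the bounds \eqref{tup} and \eqref{tlow} imply \eqref{loc}.

\subsection{Proof of the lower bound}

By \eqref{loc}, the time $t=t_N-sN^2$ is positive for large $N$. By continuity $w_N(t_N)=N^{d/2}$, so \eqref{contr} gives $w_N(t)\ge\frac14e^{cs}N^{d/2}$. Hence there are $\eta$ and $f$, with $\|f\|\le1$, such that the means of $f$ under $P_t(\eta,\cdot)$ and under $\bar\mu$ differ by at least $\frac14e^{cs}N^{d/2}$. By \eqref{var}, both variances are at most $CN^d$. The Chebyshev inequality gives $D_N(t)\ge1-Ce^{-2cs}$. This proves \eqref{low} and completes the proof of Theorem \ref{cutoff}.

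\section{Appendix A: The interchange of two marks}

The squared Hellinger distance between two laws is $\int(\sqrt{dP}-\sqrt{dP'})^2$. It does not increase under a Markov kernel. It is bounded by the relative entropy, and by twice the total variation distance.

\begin{prop}\label{labels}
Let $T\ge8(R+2)$ be an integer. Let $\{x,y\}$ be a bond with $\dep(x)>T+1$, and start the marked process from $(\eta,x,y)\in\cX_2$. The squared Hellinger distance between the laws of $(\eta_T,Y_T,Y_T')$ and $(\eta_T,Y_T',Y_T)$ is at most $CT^{-1}\log T+C\delta T^{d+1}$.
\end{prop}

\begin{proof}
Let $Q\subset\mathbb Z^d$ be a cube with $T^d$ sites. Its \emph{rim} is the set of its sites within distance $R+1$ of the complement. A bond of $Q$ is \emph{inner} if it does not meet the rim. Put distinct labels on the sites of $Q$, and exchange them across each bond of $Q$ at rate one. Let $\mathcal C$ be the family of Poisson clocks of the bonds that are not inner. The observation $O_s$ consists of $\mathcal C$ and the labels on the rim during $[0,s]$, together with the positions of all labels at time $s$.

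For an inner bond $e$, let $O_s^e$ be the observation for the process in which the two labels of $e$ are interchanged at time zero. Let $\mathsf h(e,s)$ be the squared Hellinger distance between the laws of $O_s$ and $O_s^e$. A later observation is obtained from an earlier one through a Markov kernel, so $\mathsf h(e,s)$ does not increase with $s$.

Let $\mathsf S(s)$ be the conditional Shannon entropy of $O_s$ given $\mathcal C$. Given $\mathcal C$, the observation is determined by the final arrangement and by the label that enters the rim at each ring of $\mathcal C$. The expected number of these rings up to time $T$ is at most $CT^d$. Hence
$$\mathsf S(T)\le CT^d\log T .$$

Let $\mathcal F_\ve$ be generated by all the clocks up to time $\ve$. By the Markov property and the invariance under relabelling, the entropy of $O_{s+\ve}$ given $\mathcal C$ and $\mathcal F_\ve$ is $\mathsf S(s)$. Therefore $\mathsf S(s+\ve)-\mathsf S(s)$ is the expected relative entropy of the law of $O_{s+\ve}$ given $\mathcal C$ and $\mathcal F_\ve$, with respect to its law given $\mathcal C$.

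With probability $\ve+O(\ve^2)$, the only ring in $[0,\ve]$ is one ring of a given inner bond $e$. On this event, after a shift of time, the first of the two laws is the conditional law of $O^e_s$. The second is within $O(\ve)$ of the conditional law of $O_s$ in total variation. It follows that, uniformly in $s$,
$$\mathsf S(s+\ve)-\mathsf S(s)\ge\ve\sum_{e\text{ inner}}\mathsf h(e,s)-C_T\,\ve^{3/2}.$$
Summing and letting $\ve\to0$, we get $T\sum_e\mathsf h(e,T)\le\mathsf S(T)$. In each direction there are at least $cT^d$ inner bonds. So there is an inner bond $e$ parallel to $\{x,y\}$ with $\mathsf h(e,T)\le CT^{-1}\log T$.

Place $Q$ in $\La\setminus\partial\La$ so that $e=\{x,y\}$, and replace the rates of the bonds of $Q$ by one. This changes the law of the marked process up to time $T$ by at most $C\delta T^{d+1}$ in total variation. In the modified process we regard the labels as containers that carry the occupation numbers and the marks. The transitions other than the exchanges in $Q$ read and modify only the sites outside $Q$ and the contents of the containers on the rim. Hence, for the given initial contents, the state at time $T$ is obtained from $O_T$ through a Markov kernel. Since $\eta(x)=\eta(y)$, applying the same kernel to $O^e_T$ gives the state with the two marks interchanged. The squared Hellinger distance for the modified process is therefore at most $\mathsf h(e,T)$, and the proposition follows.
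\end{proof}

\end{document}
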